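# Asymptotic expansion of the error in best uniform rational approximation of $x^\alpha$ on $[0,1]$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E_{mn}$ be the minimal error in uniform approximation of $x^\alpha$ on $[0,1]$ by rational functions of type $(m,n)$. For every noninteger $\alpha>0$ and fixed $m-n$, we expand $E_{mn}$ to all orders in $n^{-1/2}$. Stahl's formula is the leading term. In the case of $|x|$ the series can be summed:
$$E_{2n,2n}(|x|,[-1,1])=8e^{-\pi\sqrt{2n+3/4}}\,\bigl(1+O(e^{-c\sqrt n})\bigr).$$
We also prove a strong error formula that holds uniformly in the whole Walsh table as $\min(m,n)\to\infty$.

## 1. Introduction

Write $\mathscr R_{mn}$ for the real rational functions with numerator degree at most $m$ and denominator degree at most $n$, and put
$$E_{mn}=E_{mn}(x^\alpha,[0,1]):=\min_{r\in\mathscr R_{mn}}\ \max_{0\le x\le1}|x^\alpha-r(x)|.\tag{1.1}$$
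The minimizer is unique. Passing from $x$ to $x^2$ therefore gives
$$E_{2m,2n}(|x|^{2\alpha},[-1,1])=E_{mn}(x^\alpha,[0,1]).\tag{1.2}$$

Polynomials approximate $|x|$ only at an algebraic rate [Be], and Newman [Ne] discovered that rational functions converge root-exponentially. Ganelius [Ga] and Vjacheslavov [Vj] found the exponent $-2\pi\sqrt{\alpha n}$ for $E_{nn}$. Stahl then proved
$$\lim_{n\to\infty}e^{2\pi\sqrt{\alpha n}}E_{nn}=4^{1+\alpha}|\sin\pi\alpha|.\tag{1.3}$$
The case $\alpha=1/2$ is in [St1]. The general case was announced in [St2] and proved in detail in [St3]. It is still quoted as the sharpest result on the problem (see [Hu, §4]).

Formula (1.3) leaves two questions open. The first concerns the terms beyond the limit. From high precision computations, Varga, Ruttan and Carpenter [VRC] conjectured an asymptotic series
$$e^{\pi\sqrt{2n}}E_{2n,2n}(|x|,[-1,1])\sim8+\frac{K_1}{\sqrt n}+\frac{K_2}{n}+\cdots,\tag{1.4}$$
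with $K_1\approx-6.6643$ and $K_2\approx2.7758$. The second concerns unbounded $m-n$. Saff and Stahl [SS] studied convergence, poles and zeros along ray sequences with $m\ge n$, but we know of no analogue of (1.3) there. We answer both questions.

The rescaling and the inverse Joukowski transformation used below come from Stahl's work. Comb domains were applied to related extremal problems in [EY] and [NPVY], and the dissection in Lemma 2 resembles the nets of [EG]. Identity (4.1) and the summation in Section 6 are analogous to devices used for Bethe equations (cf. [DV]). Formula (1.3) itself is not used.

## 2. The results

Throughout, $\alpha>0$ is not an integer, and
$$\ell:=\min(m,n),\qquad \nu:=m-n-\alpha,\qquad \Lambda:=\log\frac{4^{1+\alpha}|\sin\pi\alpha|}{E_{mn}}.$$

**Theorem 1.** *There is a real number $\kappa(\alpha)$ such that, for each fixed $m-n\in\mathbb Z$, we have a complete asymptotic expansion*
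$$\frac{\Lambda^2}{4\pi^2\alpha}\sim\frac{m+n}2+\kappa(\alpha)+\sum_{j\ge1}d_j\Lambda^{-j}\qquad(n\to\infty).\tag{2.1}$$
*The $d_j$ are determined explicitly from $\alpha$ and $\nu^2$ by the iteration (5.5). Their series begins with*
$$-\frac{4\nu^2-1}{8(\Lambda-2\alpha)}+O(\Lambda^{-3}).$$
*Consequently $e^{2\pi\sqrt{\alpha n}}E_{mn}$ has a complete asymptotic expansion in powers of $n^{-1/2}$. In particular,*
$$E_{nn}=4^{1+\alpha}|\sin\pi\alpha|\exp\Bigl(-2\pi\sqrt{\alpha(n+\kappa(\alpha))}+\frac{4\alpha^2-1}{16n}+O(n^{-3/2})\Bigr).\tag{2.2}$$

**Theorem 2.** *We have $\kappa(1/2)=3/8$. There is $c>0$ such that, for $m=n$ and for $m=n+1$,*
$$E_{2m,2n}(|x|,[-1,1])=8e^{-\pi\sqrt{m+n+3/4}}\,\bigl(1+O(e^{-c\sqrt n})\bigr).\tag{2.3}$$

**Theorem 3.** *Let $\lambda:=|m-n|/(2\sqrt{\alpha\ell})$. As $\ell\to\infty$, uniformly in $m$ and $n$,*
$$E_{mn}=\frac{4^{1+\alpha}|\sin\pi\alpha|}{(1+\lambda^2)^{\alpha}}\,e^{-2\alpha\lambda\operatorname{arccot}\lambda}\,e^{-2\pi\sqrt{\alpha\ell}}\,\bigl(1+O(\ell^{-1/2})\bigr).\tag{2.4}$$

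*Remarks.* (1) Theorem 2 proves (1.4) and identifies all its coefficients. The first two are $K_1=-3\pi/\sqrt2$ and $K_2=9\pi^2/32$. Even for $(m,n)=(1,0)$, the main term of (2.3) is $0.1253\ldots$, while the true error is $1/8$.

(2) By Theorem 3, Stahl's constant persists exactly when $m-n=o(\sqrt\ell)$. If $|m-n|/\sqrt\ell\to\infty$, as on every nondiagonal ray, then
$$E_{mn}\sim4^{1+\alpha}|\sin\pi\alpha|\Bigl(\frac{4\alpha\ell}{e^2(m-n)^2}\Bigr)^{\alpha}e^{-2\pi\sqrt{\alpha\ell}}.$$
Theorem 2 shows that the order of the remainder in (2.4) cannot be improved in general.

(3) We have no closed form for $\kappa(\alpha)$ when $\alpha\ne1/2$. It equals $\frac12(1-\omega-\alpha/6)$, where $\omega$ is the limiting phase in Lemma 6. It is the only constant in (2.1) that is not explicit. Bounded $\ell$, which includes Bernstein's problem, is not covered.

## 3. Transformation of the error function

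We assume that $\ell$ is large. The positive constants $c,C,\delta$ depend only on $\alpha$ and may change from line to line. Put $N:=m+n+1$ and $\mu:=|\nu|$, so that
$$|N-\mu-2\ell-1|\le\alpha.\tag{3.1}$$
We write $z=e^s$ with $s=\sigma+i\tau$ and $0\le\tau\le\pi$. Values on the negative axis are limits from the upper half-plane $\mathbb C_+$.

Define $X$ by $X^\alpha E_{mn}=4|\sin\pi\alpha|$. Then $\Lambda=\alpha\log 4X$, and $X\to\infty$ with $\ell$. Let $r=p/q$, in lowest terms, be the best approximant to $x^\alpha$ on $[0,X]$, and set
$$f:=z^\alpha-r,\qquad F:=qf,\qquad g:=r/z^\alpha .$$
The norm of $f$ on $[0,X]$ is $4|\sin\pi\alpha|$.

**Lemma 1.** (a) *$F$ has exactly $N$ zeros in $\mathbb C\setminus(-\infty,0]$, namely simple zeros $x_1<\dots<x_N$ in $(0,X)$. It has none on $(-\infty,0]$, and the increment of $\arg F$ from $-\infty$ to $0$ is $\Delta:=\frac\pi2(N+1-\alpha-\mu)$.*

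(b) *On $\overline{\mathbb C}_+\setminus\{0\}$, the function $g$ is locally univalent except at simple critical points $\xi_j\in(x_j,x_{j+1})$, $1\le j<N$. At infinity, $g\sim az^\nu$ with $a\sin\pi\mu>0$.*

(c) *We have $f=-2\sin\pi\alpha\,(\Phi+1/\Phi)$, where $\Phi$ is analytic with $|\Phi|<1$ in $\mathbb C_+$ and is real on $(X,\infty)$. On $[0,X]$ we have $\Phi=e^{i\phi}$, with $\phi$ increasing from $0$ to $\pi N$. Moreover,*
$$|\Phi(z)|\le(2|z|^{-\alpha})^{\tau/\pi},\qquad x\phi'(x)\ge\tfrac1\pi\log(x^\alpha/2),\qquad x_j\le e^{C\sqrt j},\qquad X\le e^{C\sqrt N}.\tag{3.2}$$

*Proof.* (a) If $r$ has defect $d$, the alternation theorem gives $F$ at least $N-d$ positive zeros. Descartes' rule for real exponents allows at most $N-2d$. Hence $d=0$. Moreover, all $N+1$ coefficients of $F$ are nonzero, and they alternate in sign when ordered by exponent.

The same rule shows that any $N$ positive nodes, counted with multiplicity, determine a function $z^\alpha q-p$ up to a factor. Its coefficients are nonzero, and $p,q$ are coprime. In particular it does not vanish on $(-\infty,0]$. Its number of zeros in the slit plane is therefore unchanged when all nodes move to $1$. It then becomes a multiple of the Padé remainder
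$$(1-z)^N\,{}_2F_1(m+1-\alpha,\,n+1;\,N+1;\,1-z).$$
For $a_1,a_2>0$ and $a_3\ge a_1+a_2$, the function ${}_2F_1(a_1,a_2;a_3;\cdot)$ has no zeros outside $[1,\infty)$ ([Ru]; [DL, §15.13]). So there are exactly $N$ zeros. The argument principle gives $\Delta=\pi(N-\max(m,n+\alpha))$, which is the stated value.

(b) The polynomial $z^{\alpha+1}q^2g'$ has degree $N-1$, and Rolle's theorem locates all its zeros. The sign of $a$ follows from the alternation of the coefficients.

(c) For real $y$, the function $F-yq$ has no zero on the negative axis and has the same leading term as $F$. Its number of zeros in the slit plane can thus change only at $y=f(0)$.

The alternation of the coefficients gives $f(0)\sin\pi\alpha<0$. On the negative axis, $\operatorname{Im}f=|z|^\alpha\sin\pi\alpha$. So when $y$ moves from $0$ past $f(0)$, the limit of $\arg((f-y)/\sin\pi\alpha)$ at $0-$ drops from $\pi$ to $0$. The number of zeros then drops to $N-1$.

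But equioscillation supplies $N$ zeros in $(0,X)$ whenever $|y|<4|\sin\pi\alpha|$. Hence $f(0)=-4\sin\pi\alpha$, and for such $y$ there are no other zeros. Inverting the Joukowski map now gives $\Phi$ and $\phi$.

On the negative axis, $1/|\Phi|\ge|\operatorname{Im}(\Phi+1/\Phi)|=|z|^\alpha/2$. The Poisson inequality for $\log|\Phi|$ gives the first estimate in (3.2), and letting $\tau\to0$ gives the second. Integration gives the last two, since $\phi(x_j)=(j-\frac12)\pi$. ∎

We next introduce
$$T:=\frac{z^\alpha}{\Phi+1/\Phi}=\frac{2\sin\pi\alpha}{g-1},\qquad\Psi:=\frac{2\sin\pi\mu}{g^{\pm1}-1},$$
where the sign is that of $\nu$. Both functions are analytic in $\mathbb C_+$ and have poles at the $x_j$. A direct calculation gives
$$\Psi+ie^{-i\pi\mu}=(-1)^N(T-ie^{i\pi\alpha}),\qquad T-ie^{i\pi\alpha}=-ie^{i\pi\alpha}\,\overline F/F\ \text{ on }(-\infty,0).\tag{3.3}$$
Thus $\Psi$ maps the negative axis into the circle $\Gamma$ of radius $1$ about $-ie^{-i\pi\mu}$. This circle passes through $0$.

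We compare $\Psi$ with a quotient of modified Bessel functions on the quadrant $\mathcal Q:=\{-\pi/2<\arg\zeta<0\}$:
$$\Psi_\mu(\zeta):=\frac{\pi I_\mu(\zeta)}{K_\mu(\zeta)}=\frac{2\sin\pi\mu}{I_{-\mu}(\zeta)/I_\mu(\zeta)-1}=\frac{iK_\mu(e^{i\pi}\zeta)}{K_\mu(\zeta)}-ie^{-i\pi\mu}.$$
The following facts are standard [DL, Ch. 10]. The function $\Psi_\mu$ has no zeros or poles in $\mathcal Q$, and it increases from $0$ to $\infty$ on the positive axis. At infinity, $\Psi_\mu+ie^{-i\pi\mu}\sim e^{2\zeta}$. On the imaginary axis,
$$\Psi_\mu(-it)=2\sin\theta\;e^{-i(\pi\mu+\theta)},\qquad \theta(t):=\tfrac\pi2+\arg H^{(1)}_\mu(t),$$
and $\theta$ increases from $0$ to $\infty$.

Write $\log\Psi_\mu=u-i\vartheta$. On the imaginary axis, $\vartheta=\pi\mu+\theta+\pi\lfloor\theta/\pi\rfloor$. By the argument principle, $\log\Psi_\mu$ maps $\mathcal Q$ conformally onto
$$\Omega:=\{0<\vartheta\le\pi\mu\}\cup\{\vartheta>\pi\mu,\ e^u>2\sin(\vartheta-\pi\mu)\}.$$
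Where $\vartheta>\pi\mu$, the value $\Psi_\mu$ lies outside $\Gamma$.

**Lemma 2.** *For each integer $j$ with $\alpha<j\le\ell$ there is a crosscut $\gamma_j$ of $\mathbb C_+$, from the negative axis to $\xi_j$, with the following property. A branch $L=u-i\vartheta$ of $\log\Psi$ maps the unbounded component $D_j$ of $\mathbb C_+\setminus\gamma_j$ conformally onto $\Omega\cap\{\vartheta<(N-j)\pi\}$, with the slits*
$$\vartheta=(N-k)\pi,\quad u\ge\log|\Psi(\xi_k)|\qquad(j<k<N)$$
*removed. The $k$th slit corresponds to $(x_k,x_{k+1})$. On $\gamma_j$ we have $\vartheta=(N-j)\pi$ and $u<\log|\Psi(\xi_j)|$.*

*The function $\zeta(z)$ defined by $L=\log\Psi_\mu(\zeta)$ is positive on $(x_N,\infty)$ and imaginary on the negative axis, where*
$$\theta=\Delta+\arg(F/F(0)).\tag{3.4}$$
*Also, $\zeta^2$ is analytic at $\infty$ and has a simple zero there.*

*Proof.* By Lemma 1(b), the equation $g^{\pm1}=I_{-\mu}(\zeta)/I_\mu(\zeta)$ has a solution $\zeta^2=a'/z+\cdots$ near $\infty$, with $a'>0$. Both $\Psi$ and $\Psi_\mu$ traverse $\Gamma$ with nonzero derivative. Hence $\zeta$ continues along the whole negative axis, and (3.3) gives (3.4).

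It follows that $L^{-1}$ is defined near the left end of each horizontal line of $\Omega$ with
$$0<\vartheta<\pi\mu+2\Delta-\pi=\pi(N-\alpha).$$
Continue it to the right. In other words, lift the rays $\arg\Psi=-\vartheta$ to $\mathbb C_+$. Since there are no critical points in $\mathbb C_+$, distinct lifts are disjoint, and each continues until it reaches the boundary.

No lift ends on the negative axis. Indeed, points of $\mathbb C_+$ near that axis are mapped outside $\Gamma$, and a ray from $0\in\Gamma$ never reaches $\Gamma$ from outside. No lift ends at $\infty$, where $\Psi=0$. On $[0,\infty)$ the function $\Psi$ is real.

Thus a lift with $\vartheta\notin\pi\mathbb Z$ exists for all $u$ and ends at some $x_k$. This endpoint is locally constant in $\vartheta$. A lift with $\vartheta\in\pi\mathbb Z$ ends at some $\xi_k$ or at $0$. The second case is impossible, because that lift would separate the lifts with slightly larger $\vartheta$ from all the $x_k$.

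If a lift ends at $\xi_k$, its neighbors on the two sides follow the real axis to $x_{k+1}$ and to $x_k$. The lifts with small $\vartheta$ follow $(x_N,\infty)$ to $x_N$. By induction, the lift with $\vartheta=(N-k)\pi$ ends at $\xi_k$. Call it $\gamma_k$. For $k\le\ell$ it starts on the negative axis, by (3.1).

The lifts with $\vartheta<(N-j)\pi$ fill an open set whose boundary in $\mathbb C_+$ is $\gamma_j$. This set is therefore $D_j$. ∎

**Lemma 3.** *There are an index $j_0\le\alpha+4$, a constant $A$, and a radius $B=B_\ell=e^{c\sqrt\ell}$ such that $\gamma_{j_0}\subset\{|z|<A\}$ and $\overline{D_\ell}\subset\{|z|>B\}$. In particular, $X>B$.*

*Proof.* We use a standard estimate [Vu, §§5, 7]. If two continua in $\overline{\mathbb C}_+$ have diameters at least $d$ and distance at most $td$, their extremal distance in $\mathbb C_+$ is at most $C\log(2+t)$.

The minimum of $|T|$ on $(x_j,x_{j+1})$ is attained at $\xi_j$. Hence $|T(\xi_j)|\le x_{j+1}^\alpha/2$. For $\alpha<j\le\ell$, the values $T(\xi_j)$ alternate in sign and avoid the interval between $0$ and $-2\sin\pi\alpha$, since $\Psi(\xi_j)$ lies outside $\Gamma$. It follows that $x_j\ge c$ for $j\ge\lceil\alpha\rceil+2$.

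Call $j$ *regular* if $\sin\pi(N-j-\mu)>0$. This holds for every second index. For regular $j$, the set $L(\gamma_j)$ is a horizontal segment starting at $u=\log|2\sin\pi\alpha|$. By (3.2), its length is at most $C\sqrt j$. Choose a regular $j_0\in\{\lceil\alpha\rceil+2,\lceil\alpha\rceil+3\}$. Then $c\le\xi_{j_0}\le C$.

Suppose that $\gamma_{j_0}$ reaches $|z|=A$, where $A$ is a large constant. Its extremal distance from $[A,2A]$ is then at most $C$. But $u\ge c\log A$ on $[A,2A]$, so in the $L$-plane this distance is at least $c\log\log A$. This contradiction proves the first assertion.

For each regular $j\in(j_0,\ell)$, put the density $j^{-1/2}$ on the unit neighborhood of $L(\gamma_j)$. These neighborhoods are disjoint. Every curve from $\gamma_{j_0}$ to $D_\ell$ has length at least $c\sqrt\ell$ in this metric, and the total area is at most $C\sqrt\ell$. The extremal distance is therefore at least $c\sqrt\ell$. Since $\operatorname{diam}\gamma_{j_0}\ge c$, the second assertion follows. ∎

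Where $u>0$ or $\vartheta>\pi\mu$, define
$$\mathcal H(\zeta):=\log\Psi_\mu+\log(1+ie^{-i\pi\mu}/\Psi_\mu).$$
The argument of the second logarithm has positive real part there, and we take its principal value. Then $e^{\mathcal H}=iK_\mu(e^{i\pi}\zeta)/K_\mu(\zeta)$, and
$$\mathcal H(-it)=i(\pi/2-\pi\mu-2\theta).\tag{3.5}$$
We also need Debye's function
$$\eta(\zeta):=\sqrt{\mu^2+\zeta^2}+\mu\log\frac{\zeta}{\mu+\sqrt{\mu^2+\zeta^2}}.$$

**Lemma 4.** *If $d\ge C$, and if $u\ge d$ or $\vartheta\ge\pi\mu+d$, then $\mathcal H=2\eta+O(1/d)$, uniformly in $\mu$.*

*Proof.* In the variable $\eta$, the functions $(\mu^2+\zeta^2)^{1/4}K_\mu(\zeta)$ and $(\mu^2+\zeta^2)^{1/4}K_\mu(e^{i\pi}\zeta)$ solve
$$y''=(1+V)y,\qquad V=\frac{\zeta^2(4\mu^2-\zeta^2)}{4(\mu^2+\zeta^2)^3}.$$
In the quadrant $\operatorname{Re}\eta\ge0\ge\operatorname{Im}\eta$ we have $|V|\le C|\eta+i\pi\mu/2|^{-2}$. By homogeneity, $C$ is independent of $\mu$.

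Let $d'$ be the distance from $2\eta$ to the segment $[-i\pi\mu,0]$. Then $\int|V||d\eta|=O(1/d')$ along the horizontal path to $+\infty$ and along the vertical path to $-i\infty$. By the Liouville–Green theorem [Ol, Ch. 6, §11], the two solutions are multiples of $e^{\mp\eta}(1+O(1/d'))$. Their behavior at infinity fixes the multiples. Thus $e^{\mathcal H}=e^{2\eta}(1+O(1/d'))$ in this quadrant when $d'\ge C_0$, for a suitable constant $C_0$.

On the connected set described in the lemma, $\mathcal H$ has distance at least $d-C$ from that segment. A path in this set that starts at a large positive $\zeta$ can therefore never reach the curve $d'=C_0$. The assertion follows. ∎

## 4. The phase near the origin

By Lemma 3, the half-annulus $A\le|z|\le B$ lies between $\gamma_{j_0}$ and $\gamma_\ell$. In it we set
$$H:=\mathcal H(\zeta(z))+i\pi N,\qquad W:=-\log\Phi,$$
with $W=-i\phi$ on the positive axis. Then $e^H=T-ie^{i\pi\alpha}$. Both $H$ and $W$ have positive real part in the interior. The real part of $W$ vanishes for $\tau=0$, and that of $H$ vanishes for $\tau=\pi$.

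With principal logarithms,
$$G:=H+\log(1+\Phi^2)=\alpha s-W-\log(1+ie^{i\pi\alpha}e^{-H}).\tag{4.1}$$
Indeed, the exponentials of the two sides agree. Their imaginary parts both tend to $(j-\frac12)\pi$ as $z\downarrow x_j$.

From (3.4) and (3.5) we also obtain
$$\operatorname{Im}H=\pi\alpha-\pi/2-2\arg(F/F(0))\qquad(\tau=\pi).\tag{4.2}$$

**Lemma 5.** *Let $Q(s):=\alpha s+\frac{i\alpha}{2\pi}s^2$. There is a real number $\omega_{mn}$ such that*
$$G=Q(s)+i\pi\omega_{mn}+O(B^{-\delta})\qquad(B^{1/3}\le|z|\le B^{2/3},\ 0\le\tau\le\pi).\tag{4.3}$$
*In this range, $G=\alpha s-W+O(B^{-\delta})$ for $\tau\le\pi/2$, and $\Phi=O(B^{-\delta})$ for $\tau\ge\pi/2$.*

*Proof.* We may take $A$ large, and we work in $2A\le|z|\le B/2$. On the positive axis, $|e^H|\ge x^\alpha/2-1$. Harmonic measure therefore gives $\operatorname{Re}H\ge c\log|z|$ for $\tau\le2\pi/3$. By (3.2), $\operatorname{Re}W\ge c\log|z|$ for $\tau\ge\pi/3$. Hence
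$$G=\alpha s-W+O(|z|^{-\delta})\quad(\tau\le\tfrac{2\pi}3),\qquad G=H+O(|z|^{-\delta})\quad(\tau\ge\tfrac\pi3).$$
In the first sector $|T|\ge1$, and in the second $|T|\le|z|^\alpha$. It follows that $\operatorname{Re}G=O(\log|z|)$ throughout.

On both straight sides, $\operatorname{Re}(G-Q)=O(|z|^{-\delta})$. We may assume $\delta\le1/2$. Comparison with a constant multiple of
$$\bigl(|z|^{-\delta}+(|z|/B)^{\delta}\log B\bigr)\cos\delta(\tau-\pi/2)$$
shows that $\operatorname{Re}(G-Q)=O(B^{-\delta})$ for $B^{1/4}\le|z|\le B^{3/4}$, with a smaller $\delta$.

Now $\operatorname{Re}(\alpha s-W-Q)$ vanishes for $\tau=0$, and $\operatorname{Re}(H-Q)$ vanishes for $\tau=\pi$. By reflection and interior estimates, the $s$-derivatives of $\alpha s-W-Q$ and $H-Q$ are $O(B^{-\delta})$ for $\tau\le\pi/2$ and $\tau\ge\pi/2$, respectively. Integration gives (4.3). ∎

**Lemma 6.** *There is a number $\omega=\omega(\alpha)$ such that $\omega_{mn}=\omega+O(B^{-\delta})$.*

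*Proof.* Let two best approximants, labelled $1$ and $2$, satisfy Lemma 5 with error $O(\epsilon)$, $\epsilon=B^{-\delta}$, for $B^{1/2}/4\le|z|\le4B^{1/2}$. We show that $\pi|\omega_1-\omega_2|\le\epsilon^{1/3}$. The lemma then follows by comparing $(m,n)$ with $(\ell,\ell)$, comparing $(j,j)$ with $(j+1,j+1)$, and summing over $j\ge\ell$.

Suppose that $\beta_0:=\pi(\omega_1-\omega_2)>\epsilon^{1/3}$. By (3.2), we can choose $\rho\in[B^{1/2},2B^{1/2}]$ with $\phi_1(\rho)=\pi M$ for an integer $M$.

If $\beta_0$ is within $\pi/2$ of one of $2\pi,4\pi,\dots$, put $l:=\pi^2/(\alpha\log\rho)$ and $\beta:=\beta_0-\pi$. Otherwise put $l:=0$ and $\beta:=\beta_0$. Replace $f_2(z)$ by $e^{-\alpha l}f_2(e^lz)$, and compose $q_2,T_2,\Phi_2,G_2$ with $z\mapsto e^lz$.

In both cases $\beta>0$ and $\epsilon':=\epsilon+l=o(d^2)$, where $d:=\operatorname{dist}(\beta,2\pi\mathbb Z)$. On the arc $|z|=\rho$,
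$$G_2=G_1-i\beta+O(\epsilon'),\qquad \Phi_2^2=e^{-2i\beta}\Phi_1^2+O(\epsilon').$$

Consider the real polynomial $P:=q_1q_2(f_1-f_2)$. Since $|f_2|\le4|\sin\pi\alpha|$ on $[0,\rho]$, it weakly alternates in sign at the points where $\phi_1=0,\pi,\dots,M\pi$. Thus $P$ has at least $M$ zeros in $[0,\rho]$, counted with multiplicity.

We count its zeros a second time. Put $U_k:=q_k/\Phi_k$, a constant multiple of $F_k/(1+\Phi_k^2)$. This function has no zeros or poles in the closed half-disc. On the arc,
$$\begin{aligned}P&=\text{const}\cdot z^{-\alpha}U_1U_2\bigl[(1+\Phi_1^2)e^{G_2}-(1+\Phi_2^2)e^{G_1}\bigr]\\&=\text{const}\cdot z^{-\alpha}U_1U_2\,e^{G_1}(e^{-i\beta}-1)\bigl[1-e^{-i\beta}\Phi_1^2+O(\epsilon'/d)\bigr].\end{aligned}$$
For $\tau\le\pi/2$ we have
$$\Phi_1^2=\exp\bigl(-\tfrac{2\alpha}\pi\sigma\tau-\tfrac{i\alpha}\pi\tau^2+O(\epsilon)\bigr),$$
and for $\tau\ge\pi/2$ this function is small. Hence $|1-e^{-i\beta}\Phi_1^2|\ge cd$ on the arc. In particular, $P$ has no zero there.

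Let $\beta'\in(0,2\pi)$ be congruent to $\beta$ modulo $2\pi$. From $\rho$ to $-\rho$, the argument of the last bracket changes by $(\beta'-\pi)/2+o(1)$. By (4.2), the argument of $U_k$ changes by
$$\phi_k(\rho)+\tfrac12\bigl(\pi\alpha-\pi/2-\operatorname{Im}G_k(-\rho)\bigr)+o(1).$$
Finally, $\operatorname{Im}G_1(\rho)=\pi M+o(1)$ and $\phi_2(\rho)=\pi M-\beta+o(1)$. Adding the increments, we find that $P$ has
$$M-1-\frac{\beta-\beta'}{2\pi}\le M-1$$
zeros in $|z|<\rho$. This is a contradiction. The two labels may be interchanged, so the claim is proved. ∎

## 5. Proofs of Theorems 1 and 3

Both proofs use the same contour integrals. For a parameter $b\in(B,\infty]$, put
$$Y:=\Bigl(\frac1X+\frac1b\Bigr)^{-1},\qquad w_\infty:=1+\frac bX,\qquad z=\frac{Yw}{1-w/w_\infty},\qquad w_0:=\frac{B^{1/2}}Y.$$
The points $z=0,X,\infty,-b$ correspond to $w=0,1,w_\infty,\infty$. When $b=\infty$, we simply have $w=z/X$.

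Let $h$ be a function of $\zeta$, regarded as an analytic function of $w$ in $\mathbb C_+\cap\{|w|>w_0\}$. Assume that $\operatorname{Re}h=0$ for $w<-w_0$, and that
$$h=\mathcal H+ih_0+O(\epsilon)\quad\text{on }[w_0,1]\text{ and on }|w|=w_0,\tag{5.1}$$
where $h_0$ is real and $\pi N-h_0=O(\ell)$. In both applications $h$ has at most logarithmic singularities at the finite boundary points.

Let $\mathcal C$ consist of $[1,2]$ followed by the upper semicircle $|w|=2$, and put
$$S_j:=\operatorname{Im}\int_{\mathcal C}\frac{h\,w^{j-1}}{\sqrt{w-1}}\,dw.$$

**Lemma 7.** *If $b=\infty$, then*
$$S_j=\int_0^1\frac{\alpha\log (Yt)}{\sqrt{1-t}}\,t^{j-1}dt+O\bigl(2^j(\epsilon+B^{-\delta})\bigr)\qquad(j\ge1),\tag{5.2}$$
$$S_0=\frac\alpha2\log^24Y+\frac{\alpha\pi^2}6+\pi h_0-\pi^2(N-\omega)+O\bigl((\epsilon+B^{-\delta})\log Y\bigr).\tag{5.3}$$
*If $b<\infty$, the same formulas hold with an additional error $O(1)$.*

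*Proof.* By reflection, $\Phi$ is analytic and bounded by $1$ for $z\notin(-\infty,X]$. On the part of this cut where $w\notin[-1,1]$, we have $z\le-Y/2$ and hence $\Phi=O(Y^{-\alpha})$. Seen from $|w|=2$, that part has harmonic measure at least $c$. Thus $\Phi=O(B^{-\delta})$ on $|w|=2$.

Also, $\Phi$ is real on $(1,w_\infty)$. We may therefore replace $h$ in $S_j$ by $\mathcal G:=h+\log(1+\Phi^2)$, at a cost of $O(2^jB^{-\delta})$.

Apply Cauchy's theorem to $\mathcal G\,w^{j-1}/\sqrt{w-1}$ in the half-annulus $w_0<|w|<2$, and take imaginary parts. The function $\mathcal G$ is bounded near the points $x_k$. On $[-2,-w_0]$ its real part is $O(B^{-\delta})$. On $[w_0,1]$,
$$\operatorname{Re}\mathcal G=\alpha\log(Yw)-\alpha\log(1-w/w_\infty)+O(\epsilon+B^{-\delta}).$$
The second term contributes $O(1)$, and it is absent if $b=\infty$. On the small arc, Lemmas 5 and 6 give
$$\mathcal G=Q(\log Yw)+i(h_0+\pi\omega-\pi N)+O(\epsilon+B^{-\delta}).$$
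For $j\ge1$ this arc contributes $O(\ell w_0)$, which proves (5.2).

For $j=0$, put $\sigma_0:=\log(Yw_0)$. Up to the stated error, the arc contributes
$$\int_0^\pi\operatorname{Im}\mathcal G\,d\tau=\frac\alpha2\sigma_0^2+\frac{\alpha\pi^2}3+\pi(h_0+\pi\omega-\pi N).$$
The beta integral has the expansion
$$\int_0^1\frac{t^{a-1}\,dt}{\sqrt{1-t}}=\frac1a+\log4+\Bigl(\frac{\log^24}2-\frac{\pi^2}6\Bigr)a+\cdots.$$
Consequently,
$$\int_{w_0}^1\frac{\log(Yt)}{t\sqrt{1-t}}\,dt=\frac12\log^24Y-\frac12\sigma_0^2-\frac{\pi^2}6+O(B^{-\delta}).$$
These two contributions give (5.3). ∎

We have $u\ge c\sqrt\ell$ on $[w_0,1]$. By (3.1) and Lemma 3, we have $\vartheta\ge\pi\mu+c\ell$ on $|w|=w_0$. Lemma 4 therefore applies on both sets, with $d=c\sqrt\ell$.

**Proof of Theorem 1.** Here $\mu$ is fixed, and constants may depend on it. Take $b=\infty$. By (3.2) and Lemma 3, $\Lambda\asymp\sqrt n$.

Hankel's expansion of $K_\mu$ gives, uniformly as $\zeta\to\infty$ in $\overline{\mathcal Q}$,
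$$\mathcal H\sim2\zeta+\sum_{j\ge1}c_j(2\zeta)^{1-2j},\qquad c_1=-\frac{4\mu^2-1}2.\tag{5.4}$$
The sum is the formal series $\log\bigl(\sum a_k(-\zeta)^{-k}/\sum a_k\zeta^{-k}\bigr)$, where
$$a_k=\frac1{k!\,8^k}\prod_{j=1}^k\bigl(4\mu^2-(2j-1)^2\bigr).$$
Let $h$ be (5.4) truncated at $j=R$. By Lemma 4, $|\zeta|\ge c\Lambda$ on the sets in (5.1). So (5.1) holds with $h_0=0$ and $\epsilon=\Lambda^{-2R-1}$.

By reflection, $\psi:=2\zeta/\sqrt{w-1}$ is single-valued and analytic in $|w|>1$. Its only zero there is a simple one at infinity. We have
$$\frac h{\sqrt{w-1}}=\psi+Z_R(\psi),\qquad Z_R(\psi):=\sum_{j=1}^Rc_j(w-1)^{-j}\psi^{1-2j},$$
and $S_j/\pi$ is the Laurent coefficient of $w^{-j}$ in this function.

Let $\mathcal P$ be the projection onto negative powers of $w$. Summing (5.2), we obtain for $|w|\ge3$
$$\psi=\psi_*-\mathcal PZ_R(\psi)+O(\Lambda^{-2R-1}/|w|),\qquad\psi_*(w):=\frac1\pi\int_0^1\frac{\Lambda+\alpha\log(t/4)}{\sqrt{1-t}}\,\frac{dt}{w-t}.\tag{5.5}$$
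The case $R=0$ gives $w\psi=w\psi_*+O(1/\Lambda)$. In particular, $|w\psi|\asymp\Lambda$ for $|w|\ge3$.

An error $O(\Lambda^{-k})$ in $\psi$ thus produces an error $O(\Lambda^{-k-2})$ in $Z_R(\psi)$. The projection $\mathcal P$ is bounded from any circle to a larger one, and $\psi_*$ is linear in $\Lambda$. Finitely many substitutions in (5.5) therefore expand $\psi$ on $|w|=4$ in powers of $1/\Lambda$ to any prescribed order. The coefficients do not depend on $n$.

Now $S_0/\pi$ is the constant Laurent coefficient of $Z_R(\psi)$, so it has such an expansion as well. By (5.3),
$$\frac{\Lambda^2}{4\pi^2\alpha}=\frac{m+n}2+\frac{1-\omega-\alpha/6}2+\frac{S_0}{2\pi^2}+O(\Lambda^{-2R}).$$
Since $R$ is arbitrary, this is (2.1), with $\kappa=\frac12(1-\omega-\alpha/6)$.

Finally, $\lim_{w\to\infty}w\psi=\frac2\pi(\Lambda-2\alpha)+O(1/\Lambda)$. Hence
$$\frac{S_0}{2\pi^2}=\frac{c_1}{4(\Lambda-2\alpha)}+O(\Lambda^{-3}).$$
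Solving (2.1) recursively for $\Lambda$ gives the remaining assertions. ∎

**Proof of Theorem 3.** Define $b$ by $\zeta(-b)=-i\mu$. The first positive zero of $J_\mu$ exceeds $\mu$, so $\vartheta<\pi\mu+\pi$ at this point. Hence $-b\in\partial D_\ell$, and $b>B$.

Take $h:=2\eta+i\pi\mu$. By Lemma 4 and (3.1), condition (5.1) holds with $h_0=\pi\mu$ and $\epsilon=\ell^{-1/2}$. The boundary values of $h$ satisfy
$$\operatorname{Re}h=0\ \ (w<-w_0),\qquad\operatorname{Im}h=\pi\mu\ \ (1<w<w_\infty),\qquad\operatorname{Im}h=0\ \ (w>w_\infty).$$
Also $h=O(|w|^{-3/2})$ at $w=\infty$, which corresponds to the turning point $\zeta=-i\mu$.

Put $t:=\sqrt{X/b}$. Deforming $\mathcal C$ onto the real axis gives
$$S_1=2\pi\mu/t,\qquad S_0=2\pi\mu\operatorname{arccot}t.$$
With $y:=\log4Y$, Lemma 7 and (3.1) now yield
$$\frac{\pi\mu}t=\alpha y+O(1),\qquad 2\pi\mu\operatorname{arccot}t=\frac\alpha2y^2-2\pi^2\ell+O(1+y\ell^{-1/2}).$$
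Since $0<t\operatorname{arccot}t<1$, we deduce that
$$y=2\pi\sqrt{\ell/\alpha}+2t\operatorname{arccot}t+O(\ell^{-1/2}),\qquad t=\lambda+O\bigl((1+\lambda)\ell^{-1/2}\bigr).$$
As $X=Y(1+t^2)$, it follows that
$$\Lambda=2\pi\sqrt{\alpha\ell}+\alpha\bigl(\log(1+t^2)+2t\operatorname{arccot}t\bigr)+O(\ell^{-1/2}).$$
The expression in the large parentheses has derivative $2\operatorname{arccot}t=O(1/(1+t))$. We may thus replace $t$ by $\lambda$, and (2.4) follows. ∎

## 6. Proof of Theorem 2

Let $\alpha=1/2$ and $m-n\in\{0,1\}$. Then $\mu=1/2$, and $\mathcal H=2\zeta$ exactly. In Lemma 7 we may take $b=\infty$, $h=2\zeta$ and $\epsilon=h_0=0$. Since then $S_0=0$, formula (5.3) becomes
$$\Lambda^2/\pi^2=m+n+1-\omega-\tfrac1{12}+O(e^{-c\sqrt n}).$$
By (1.2), it remains to show that $\omega(1/2)=1/6$. For this we take $m=n$.

We have $\Delta=(n+\frac12)\pi$. By (3.4), $r$ has $n$ poles $-p_j$, with $0<p_1<\dots<p_n$, and $\arg(F/F(0))=-\pi j$ at $-p_j$. Write $\sigma_j:=\log p_j$. Then (4.2), (4.3) and Lemma 6 give
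$$j=\frac{\sigma_j^2}{8\pi^2}+a_0+O(B^{-\delta}),\qquad a_0:=\frac18+\frac\omega2,\tag{6.1}$$
whenever $B^{1/3}\le p_j\le B^{2/3}$.

We derive a second relation between the poles. In the variable $t=\sqrt z$, the error $f$ is rational of degree $2n+1$. For $|y|<4$, Lemma 1 places all $2n+1$ solutions of $f=y$ in $(0,\sqrt X)$. Hence $\Phi$ is a Blaschke product in the half-plane $\operatorname{Re}v>0$, where $v:=(X^{-1/2}-1/t)^{1/2}$:
$$\Phi=\prod_a\frac{v-a}{v+a}.$$
Here $a$ runs through $v_0:=X^{-1/4}$, the numbers $v_k:=(v_0^2+ip_k^{-1/2})^{1/2}$, and their conjugates $\bar v_k$, $1\le k\le n$.

Since $\prod_a(v^2-a^2)=\text{const}\cdot q\,t^{-2n-1}$, we obtain
$$\frac F{1+\Phi^2}=\text{const}\cdot(1-t/\sqrt X)^{2n+1}\prod_a(1+a/v)^2.$$
Follow the argument of this identity along the negative axis from $0$ to $-p_j$, where $\Phi=0$ and $v=v_j$. Replacing $v_0$ by $0$ changes the result by $O(n(p_j/X)^{1/4})$. With $\chi(x):=2\arctan e^{-x/4}$, this gives
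$$\sum_{k=1}^n\chi(\sigma_k-\sigma_j)=\pi j+O(B^{-\delta})\qquad(p_j\le B^{2/3}).\tag{6.2}$$

Choose $M$ with $p_M\asymp B^{1/2}$, and sum (6.2) over $j\le M$. Because $\chi(x)+\chi(-x)=\pi$, the terms with $k\le M$ add up to $\pi M^2/2$. Thus
$$\sum_{j\le M<k}\chi(\sigma_k-\sigma_j)=\frac{\pi M}2+o(1).\tag{6.3}$$

We now evaluate the left side by means of (6.1). Terms with $p_j<B^{1/3}$ or $p_k>B^{2/3}$ contribute $o(1)$ in total. Put
$$\sigma(a):=\sqrt{8\pi^2(a-a_0)},\qquad\sigma_*:=\sigma(M+\tfrac12),\qquad\varphi(a,a'):=\chi(\sigma(a')-\sigma(a)).$$
Each differentiation of $\varphi$ gains a factor $O(1/\sigma_*)$, and $\iint\varphi=O(\sigma_*^2)$. The midpoint rule on unit squares therefore gives
$$\sum_{j\le M<k}\chi(\sigma_k-\sigma_j)=\iint\varphi-\frac1{24}\iint(\varphi_{aa}+\varphi_{a'a'})+o(1).$$
The integrals are over $a<M+\frac12<a'$, within the range of (6.1).

Each of the two second derivatives integrates to $\chi(0)+o(1)=\pi/2+o(1)$. Termwise integration of the arctangent series gives
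$$\int_0^\infty x\chi(x)\,dx=\pi^3,\qquad\int_0^\infty x^3\chi(x)\,dx=10\pi^5.$$
Hence, up to $o(1)$,
$$\iint\varphi=\frac1{16\pi^4}\int_0^\infty\!\!\int_0^\infty\chi(x+y)(\sigma_*-x)(\sigma_*+y)\,dx\,dy=\frac{\sigma_*^2}{16\pi}-\frac{5\pi}{48}.$$
Comparison with (6.3) yields
$$\frac{\pi M}2=\frac\pi2\Bigl(M+\frac12-a_0\Bigr)-\frac{5\pi}{48}-\frac\pi{24}+o(1).$$
Therefore $a_0=5/24$ and $\omega=1/6$. This gives $\kappa(1/2)=3/8$ and proves (2.3). ∎

## References

[Be] S. Bernstein, *Sur la meilleure approximation de $|x|$ par des polynômes de degrés donnés*, Acta Math. **37** (1913), 1–57.

[DL] *NIST Digital Library of Mathematical Functions*, dlmf.nist.gov.

[DV] C. Destri and H. J. de Vega, *Unified approach to thermodynamic Bethe Ansatz and finite size corrections for lattice models and field theories*, Nuclear Phys. B **438** (1995), 413–454.

[EG] A. Eremenko and A. Gabrielov, *Rational functions with real critical points and the B. and M. Shapiro conjecture in real enumerative geometry*, Ann. of Math. **155** (2002), 105–129.

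[EY] A. Eremenko and P. Yuditskii, *Uniform approximation of sgn(x) by polynomials and entire functions*, arXiv:math/0604324.

[Ga] T. Ganelius, *Rational approximation to $x^\alpha$ on $[0,1]$*, Anal. Math. **5** (1979), 19–33.

[Hu] D. Huybrechs, *How different is rational approximation from piecewise polynomial approximation?*, arXiv:2608.11120.

[Ne] D. J. Newman, *Rational approximation to $|x|$*, Michigan Math. J. **11** (1964), 11–14.

[NPVY] F. Nazarov, F. Peherstorfer, A. Volberg and P. Yuditskii, *Asymptotics of the best polynomial approximation of $|x|^p$ and of the best Laurent polynomial approximation of sgn(x) on two symmetric intervals*, arXiv:0903.3652.

[Ol] F. W. J. Olver, *Asymptotics and special functions*, Academic Press, 1974.

[Ru] H.-J. Runckel, *On the zeros of the hypergeometric function*, Math. Ann. **191** (1971), 53–58.

[SS] E. B. Saff and H. Stahl, *Ray sequences of best rational approximants for $|x|^\alpha$*, Canad. J. Math. **49** (1997), 1034–1065.

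[St1] H. Stahl, *Best uniform rational approximation of $|x|$ on $[-1,1]$*, Mat. Sb. **183** (1992), 85–118.

[St2] H. Stahl, *Best uniform rational approximation of $x^\alpha$ on $[0,1]$*, Bull. Amer. Math. Soc. **28** (1993), 116–122.

[St3] H. Stahl, *Best uniform rational approximation of $x^\alpha$ on $[0,1]$*, Acta Math. **190** (2003), 241–306.

[Vj] N. S. Vjacheslavov, *On the approximation of $x^\alpha$ by rational functions*, Izv. Akad. Nauk SSSR Ser. Mat. **44** (1980), 92–109.

[VRC] R. S. Varga, A. Ruttan and A. J. Carpenter, *Numerical results on best uniform rational approximation of $|x|$ on $[-1,1]$*, Mat. Sb. **182** (1991), 1523–1541.

[Vu] M. Vuorinen, *Conformal geometry and quasiregular mappings*, Lecture Notes in Math. 1319, Springer, 1988.
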